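\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title{Unit roots, congruences and simple Jacobians in characteristic two}
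\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large $g$, we construct hyperelliptic curves of genus $g$ over $\Ff_2$ with absolutely simple Jacobian and multiplicatively independent Frobenius eigenvalues. This answers a question of Howe and Zhu, in all large dimensions, for every finite field of characteristic $2$. Unless $g$ is divisible by a very large power of $2$, the numerators of the zeta functions of these curves have the largest possible Galois group.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{HZ}, E. Howe and H. J. Zhu show that every field carries absolutely simple abelian varieties of every dimension, and they ask whether Jacobians can be found among them. The open case is that of a finite field $\Ff_q$, where they obtain a positive answer in dimensions $2$ and $3$.

When $q$ is large compared with the genus $g$, one can use monodromy. Chavdarov~\cite{Ch} proved that, in suitable families, the numerator of the zeta function of most curves is irreducible with maximal Galois group. Kowalski made this uniform for $q$ odd and $\log q\gg g^2\log g$ in~\cite{K1}, and obtained multiplicative independence of the eigenvalues in~\cite{K2}. Much less is known when the field is fixed and the genus grows. Every Jacobian then has a simple factor whose dimension tends slowly to infinity~\cite{EHR}, and one can bound how often a prescribed eigenvalue occurs~\cite{ELS,KPS}. Aubry and Blache~\cite{AB} found infinitely many hyperelliptic curves over any $\Ff_q$ with separable numerator, and, conditionally, infinitely many with irreducible numerator. We have found no published result answering the question for all large $g$ over any finite field.

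We do this here for $\Ff_2$, and hence for all its extensions. For every large $g$ we produce $2^{2g-o(g)}$ hyperelliptic curves of genus $g$ with absolutely simple Jacobian and independent eigenvalues. The Galois group is maximal whenever the odd part of $g$ exceeds $g^{\eta}$, where $\eta>0$ is fixed but arbitrary. The precise results are Theorem~\ref{th-main} and Corollary~\ref{cor-simple}. We prove nothing in odd characteristic, nor for small $g$.

We choose the poles of an equation $w^2+w=F(x)$ so that nearly all the eigenvalues are already conjugate over $\Qq_2$, up to $\alpha\mapsto 2/\alpha$. Their number is a multiple of a large power of $2$, so for general $g$ many eigenvalues are left over, and we must show that no subset of these is the set of roots of a polynomial over $\Zz$. Symmetric functions of such a subset would be small integers, by the Riemann Hypothesis. We vary the residues of $F$ until, modulo a large power of $2$, none of these symmetric functions is small.

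\medskip
Section~\ref{sec-prelim} describes how the $2$-adic unit eigenvalues depend on $F$. Section~\ref{sec-cube} contains the congruence argument, which needs certain bilinear forms to have large rank. This rank is estimated in Section~\ref{sec-rank}. The results on curves are stated in Section~\ref{sec-zeta} and proved in the last three sections.

\medskip
\textbf{Background references.} Besides Weil's theorem, we quote three substantial results: the trace formula of Dwork, Reich and Monsky~\cite{Re,Mo}, and two theorems on primes recalled in Section~\ref{sec-choice}. Several of our devices are borrowed. The matrix $M$ below is a R\'edei matrix (see~\cite{HL} for Artin--Schreier extensions). Detecting congruences modulo prime powers by binomial coefficients is familiar in Chevalley--Warning arguments~\cite{Wi,Va}. Iterated differences over a cube of quadratic twists are central to Smith's work~\cite{Sm}. Lemma~\ref{lm-zero} is an elimination argument of the kind used in Mahler's method. The Galois groups of Eisenstein polynomials like those of Lemma~\ref{lm-inertia} are known~\cite{GP}. The usefulness of a single pair of eigenvalues of slope $1/2$ was observed by Lenstra and Zarhin~\cite{LZ}.

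\medskip
\textbf{Notation.} We write $k=\overline{\Ff}_2$, $\Oo$ for its ring of Witt vectors, $[c]$ for the Teichm\"uller lift of $c\in k$, and $v$ for the valuation with $v(2)=1$. The trace from a finite field to $\Ff_2$ is $\Tr$. From Section~\ref{sec-choice} on, implied constants may depend on $\eta$.

\section{Preliminaries}\label{sec-prelim}

Let $\Sigma\subset k\setminus\Ff_2$ be a non-empty finite set stable under squaring. Its orbits $\pp_i$ are called \emph{primes}. Let $d_i=|\pp_i|$ and fix $c_i\in\pp_i$. Put
$$
\cF=\Bigl\{\sum_{c\in\Sigma}\frac{a_c}{x-c}\ \Bigm|\ a_{c^2}=a_c^2\Bigr\},\qquad \cF^+=\Ff_2x^3\oplus\cF .
$$
An element of $\cF$ is given by its residues $a_i=a_{c_i}\in\Ff_{2^{d_i}}$, which are arbitrary. For $F\in\cF^+$ let
$$
L(F,T)=\prod_u\bigl(1-(-1)^{\Tr F(u)}T^{\deg u}\bigr)^{-1}\equiv\prod_i(1-T^{d_i})\pmod 2,
$$
where $u$ runs over the closed points of $\mathbf{A}^1\setminus\Sigma$. Exactly $|\Sigma|$ reciprocal roots of $L(F,T)$ are $2$-adic units. We call them the \emph{unit roots} of $F$.

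Suppose that $F\in x^3+\cF$ has all its residues non-zero. Then $w^2+w=F(x)$ defines a curve $C_F$ of genus $g=|\Sigma|+1$, and $L(F,T)=\prod(1-\beta T+2T^2)$ is the numerator of its zeta function. The polynomial $h_F=\prod(X-\beta)\in\Zz[X]$ has degree $g$, and its complex roots lie in $[-2\sqrt2,2\sqrt2]$. Its $2$-adic roots are the numbers $\alpha+2/\alpha$, for $\alpha$ a unit root, and one further root $\beta_0\in2\Zz_2$.

\medskip
Every function $\{0,1\}^N\to\Oo$ can be written uniquely as $\sum_Sc_S\eps^S$, where $S\subset\{1,\dots,N\}$ and $\eps^S=\prod_{i\in S}\eps_i$. Define
$$
\cA_N=\Bigl\{\sum c_S\eps^S\Bigm| v(c_S)\geq|S|\Bigr\}\subset
\cB_N=\Bigl\{\sum c_S\eps^S\Bigm| v(c_S)\geq|S|/2\Bigr\}.
$$
Both are complete local rings with residue field $k$. With $\xi_i=2\eps_i$ we have $\cA_N/2=k[\xi_1,\dots,\xi_N]/(\xi_1^2,\dots,\xi_N^2)$. Since $|S|-1\geq|S|/2$ for $|S|\geq2$,
\begin{equation}\label{eq-half}
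\text{an element of $\cA_N$ which has even values and is constant modulo $4$ lies in $2\cB_N$.}
\end{equation}

Let $\cC$ be the operator on differential forms, \emph{linear} over the constants, given by
$$
\cC\bigl((h_0(x^2)+xh_1(x^2))\,dx\bigr)=h_1(x)\,dx .
$$
Let $\Omega$ be the space of forms over $k$ regular on $\mathbf{A}^1\setminus\Sigma$, and let $\omega_c=dx/(x-c)$. Then $\cC\omega_c=\omega_{c^2}$ and $\res_{c^2}\cC\omega=\res_c\omega$. A pole of order $n$ at $c$ gives one of order at most $\lceil n/2\rceil$ at $c^2$, and any form without residues on $\Sigma$ is killed by a power of $\cC$. Let $\Pi$ be the permutation matrix of $c\mapsto c^2$ on $\Sigma$, and let $E(F)$ be the matrix with entries $E_{c,c'}=\res_c(F\omega_{c'})$.

\begin{lemma}\label{lm-phi}
Let $F_1,\dots,F_N\in\cF^+$ and $F_\eps=\sum\eps_iF_i$. There is $\Phi\in GL_\Sigma(\cA_N)$ with the following properties.

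\emph{(1)} The eigenvalues of $\Phi(\eps)$ are the unit roots of $F_\eps$.

\emph{(2)} Let $\Psi=\cC\circ\prod(1+\xi_iF_i)$, acting on $\Omega\otimes_k\cA_N/2$. There is a largest finitely generated submodule $\Omega^u$ on which $\Psi$ is bijective, and its formation commutes with setting $\xi_i=0$. The residue map identifies $\Omega^u$ with $(\cA_N/2)^\Sigma$, and $\Psi$ with $\Phi\bmod2$.

\emph{(3)} We have $\Phi(\eps)\equiv\Pi(1+2E(F_\eps))\pmod4$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the weak completion of $\Zz_2[x,1/\prod(x-[c])]$, with the Frobenius lift $x\mapsto x^2$. Lift $F_i$ to $\tilde F_i\in\mathcal R$. The quotient $(1+4\tilde F_i(x^2))/(1+4\tilde F_i(x))$ is congruent to $(1+2\tilde F_i)^2$ modulo $8$, so it has a square root $\Theta_i\equiv1+2\tilde F_i\pmod4$ in $\mathcal R$. The product of the values of $\Theta_i$ at the Teichm\"uller points above $u$ has square $1$ and is congruent to $1+2\Tr F_i(u)$ modulo $4$. It therefore equals $(-1)^{\Tr F_i(u)}$. Put
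$$
\Theta=\prod\Theta_i^{\eps_i}=\prod\bigl(1+\xi_i(\Theta_i-1)/2\bigr).
$$
The trace formula~\cite{Re,Mo} is the identity of Fredholm determinants
$$
L(F_\eps,T)=\frac{\det(1-T\psi_1\Theta(\eps)\mid\mathcal R\,dx)}{\det(1-T\psi_0\Theta(\eps)\mid\mathcal R)},
$$
where $\psi_0$ and $\psi_1$ are the traces along $x\mapsto x^2$. Here $\psi_1=\cC$, while $\psi_0$ is divisible by $2$. So the unit roots are those of the numerator.

Modulo $2^j$, the module $\mathcal R\,dx\otimes\cA_N$ is free on the forms $x^i\,dx$ and $(x-[c])^{-i}dx$, and $\cC\Theta$ turns poles of order $\leq n$ into poles of order $\leq n/2+O_j(1)$. For $n$ large, the numerator may thus be computed on the finite free module of forms with poles of order $\leq n$. By Fitting's lemma, this module is the direct sum of a part where $\cC\Theta$ is bijective and a part where it is nilpotent. Modulo the maximal ideal, the first part is spanned by the $\omega_c$, so the residue map identifies it with $(\cA_N/2^j)^\Sigma$. The resulting matrices are compatible as $n$ and $j$ vary, and they define $\Phi$. This gives (1) and (2).

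Finally $\Phi(0)=\Pi$, and the basis vector of $\Omega^u$ indexed by $c'$ is $\omega_{c'}$ plus multiples of the $\xi_i$ by forms without residues. Hence the coefficient of $\xi_i$ in $\Phi\bmod2$ is $\Pi E(F_i)$, which is (3).
\end{proof}

We attach to $F$ the following elements of $\Ff_2$, the second being defined when $d_i$ and $d_j$ are even:
$$
M_{ij}=\sum_{u,u'}E_{c_i^{2^u},\,c_j^{2^{u'}}},\qquad
M'_{ij}=\sum_{u,u'}(u-u')E_{c_i^{2^u},\,c_j^{2^{u'}}}\qquad(0\leq u<d_i,\ 0\leq u'<d_j).
$$
They are linear in $F$, and $M'_{ii}$ depends only on $a_i$. For $i\neq j$,
\begin{equation}\label{eq-M}
M_{ij}=\Tr\Bigl(a_i\sum_{u'}\frac1{c_i-c_j^{2^{u'}}}\Bigr),\qquad
M'_{ij}=\Tr\Bigl(a_i\sum_{u'\text{ odd}}\frac1{c_i-c_j^{2^{u'}}}\Bigr).
\end{equation}
The diagonal of $M$ is then determined by the residue theorem, which gives
\begin{equation}\label{eq-col}
\sum_iM_{ij}=\Tr(c_j^3)\qquad\text{for }F\in x^3+\cF .
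\end{equation}

\begin{lemma}\label{lm-A}
There is a square matrix $A(y)$ over $\cA_N[[y]]$, indexed by the primes, such that $\det A(y)$ is a unit times $\det(1+y-\Phi)$, and whose value at $\eps$ is
$$
\diag\bigl((1+y)^{d_i}-1\bigr)+2M(y).
$$
Here $M(y)$ has entries in $\Oo[[y]]$ and $M(0)\equiv M(F_\eps)\pmod 2$. If $d_i$ and $d_j$ are even, then $M_{ij}(y)\equiv M_{ij}(F_\eps)+yM'_{ij}(F_\eps)$ modulo $(2,y^2)$.
\end{lemma}

\begin{proof}
Put $z=1+y$. Let $e_0,\dots,e_{d_i-1}$ be the basis vectors indexed by the points $c_i^{2^u}$. In the source, use the basis $\sum z^{-u}e_u$, $e_1,\dots,e_{d_i-1}$. In the target, use the coordinates $\sum z^ue_u^*$, $e_0^*,\dots,e_{d_i-2}^*$. The $i$-th block of $z\Pi^{-1}-1$ becomes the direct sum of the scalar $z^{d_i}-1$ and an invertible triangular matrix. Let $A$ be the Schur complement of the corresponding invertible block in $z\Pi^{-1}-\Pi^{-1}\Phi$. By Lemma~\ref{lm-phi}~(3), it has the stated form, with $M_{ij}(y)\equiv\sum z^{u-u'}E_{c_i^{2^u},c_j^{2^{u'}}}$ modulo $2$.
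\end{proof}

\begin{lemma}\label{lm-beta}
If $F=x^3+f$ has all residues non-zero, then $\beta_0\equiv4\sum_{c\in\Sigma}a_c\pmod8$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm-phi} to $F_1=x^3$ and $F_2=f$, and put
\begin{equation}\label{eq-b}
b=-\sum_{u\in\Ff_2}(-1)^{F_\eps(u)}-\operatorname{tr}\Phi-2\operatorname{tr}\Phi^{-1}\in\cA_2 ,
\end{equation}
so that $b(1,1)=\beta_0$. The unit roots of $0$ and of $x^3$ come from factors $1\pm T^{d_i}$ with $d_i\geq2$, so $b(0,0)=-2$ and $b(1,0)=0$. Next, $L(f,T)$ is $1-T$ times the numerator for the ordinary curve $w^2+w=f$, so $b(0,1)=1-3=-2$. Hence $\beta_0$ is $4$ times the coefficient of $\xi_1\xi_2$ in $b$.

We compute this coefficient modulo $2$. The form $\cC(f\omega_c)$ is a combination of the $\omega_{c'}$, while $\cC(x^3\omega_c)=c\,dx+c^3\omega_{c^2}$ and $\cC(dx)=0$. So the basis vector of $\Omega^u$ indexed by $c^2$ is $\omega_{c^2}+\xi_1c\,dx$ plus $\xi_1\xi_2$ times a form without residues. The coefficient of $\xi_1\xi_2$ in the corresponding diagonal entry of $\Phi$ is
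$$
\res_c(x^3f\omega_{c^2}+cf\,dx)=a_c\,c/(1+c).
$$
The sum over $u$ contributes $f(1)=\sum a_c/(1+c)$. The total is $\sum a_c$.
\end{proof}

For instance, $F=x^3+x/(x^2+x+1)$ has $h_F=(X+1)(X^2+X-4)$, whose even root is indeed $4$ modulo $8$.

\section{Congruences for $2$-adic functions on a cube}\label{sec-cube}

Let $t\geq1$ and $B\geq1$. Take integers $J\geq K$ with
\begin{equation}\label{eq-JK}
2^K\geq2^{11}t^2,\qquad 2^J\geq4tB,
\end{equation}
and put $n=2^J-1$ and $N=2tn$. Partition $\{1,\dots,N\}$ into pairs, and give each pair a colour $\iota\in\{1,\dots,t\}$, each colour being used $n$ times. The next statement is the source of irreducibility in this paper.

\begin{proposition}\label{pr-cube}
Let $\Lambda_1,\dots,\Lambda_t\in\Oo+2\cA_N$ and $z_1,z_2,z_3\in2^K\cB_N$ take values in $\Zz_2$. Assume that in $\Lambda_\iota$ the coefficient of each $\eps_i$ is divisible by $8$, and that the coefficient of $\eps_i\eps_j$ is non-zero modulo $16$ exactly when $\{i,j\}$ is a pair of colour $\iota$. Then there is $\eps\in\{0,1\}^N$ such that none of the sums
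$$
\sum_{\iota\in I}\Lambda_\iota(\eps)+\sum_{j\in I'}z_j(\eps),\qquad\emptyset\neq I\subset\{1,\dots,t\},\quad I'\subset\{1,2,3\},
$$
is a rational integer of absolute value $\leq B$.
\end{proposition}

\begin{proof}
For a $\Zz_2$-valued function $H=\sum c_S\eps^S$ we have
$$
(1+X)^H=\prod_S\Bigl(1+\eps^S\bigl((1+X)^{c_S}-1\bigr)\Bigr),
$$
and modulo $2$ the series $(1+X)^c-1$ starts with $X^{2^{v(c)}}$. So $\binom Hj\bmod2$ is a sum of products $\prod\eps^S$, taken over families of distinct sets $S$ with $\sum2^{v(c_S)}\leq j$.

For $H_\iota=(\Lambda_\iota-\Lambda_\iota(0))/8$ we have $v(c_S)\geq\max(0,|S|-2)$. Thus $|S|\leq2\cdot2^{v(c_S)}$, with equality only for the pairs of colour $\iota$, and $\binom{H_\iota}j\bmod2$ has degree $\leq2j$. For $z_i$ plus a constant, and $S\neq\emptyset$, we have $|S|\leq2^{\lceil|S|/2\rceil}\leq2^{v(c_S)-K}$, so the degree is at most $2^{-K}j$.

Let $\mathcal N(\tau,\nu)$ be the number of $\eps$ with $H_\iota\equiv\tau_\iota\pmod{2^J}$ and $z_i\equiv\nu_i\pmod{2^{J+3}}$ for all $\iota$ and $i$. By Lucas's theorem, the indicator function of this set is congruent modulo $2$ to
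\begin{equation}\label{eq-ind}
\prod_\iota\binom{H_\iota-\tau_\iota-1}{n}\cdot\prod_{i=1}^3\binom{z_i-\nu_i-1}{2^{J+3}-1}.
\end{equation}
The sum of a function over the cube is congruent modulo $2$ to its coefficient of $\eps_1\cdots\eps_N$. In the first product of~(\ref{eq-ind}), this monomial arises exactly once, by taking all pairs of colour $\iota$ in the factor $\iota$. Hence $\sum_\nu\mathcal N(0,\nu)$ is odd. Fix $\nu$ with $\mathcal N(0,\nu)$ odd.

Put $J'=J+5-K$. The second product in~(\ref{eq-ind}) has degree $<2^{J'}$. Expand the first by
$$
\binom{H_\iota-\tau_\iota-1}{n}=\sum_{j}\binom{H_\iota}{n-j}\binom{-\tau_\iota-1}{j}.
$$
A term in which some $j$ is $\geq2^{J'}$ has total degree $<N$ and does not contribute. For $j<2^{J'}$, the parity of $\binom{-\tau_\iota-1}j$ depends only on $\tau_\iota$ modulo $2^{J'}$. Therefore $\mathcal N(\tau,\nu)$ is odd whenever all the $\tau_\iota$ are multiples of $2^{J'}$.

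Map $\Zz_2$ to $\mathbf R/\Zz$ by $a\mapsto a/2^{J+3}$. We have shown that, for any $\theta\in\mathbf R/\Zz$, there is an $\eps$ at which $z_i\equiv\nu_i$ for all $i$ and every $\Lambda_\iota$ has image within $2^{5-K}$ of $\theta$. If the conclusion fails at this $\eps$, then for some $I$ and $I'$
$$
\Bigl\||I|\theta+2^{-J-3}\sum_{j\in I'}\nu_j\Bigr\|\leq t2^{5-K}+B2^{-J-3}\leq\frac3{64t}.
$$
There are $8t$ possibilities for $(|I|,I')$, so such $\theta$ form a set of measure at most $3/4$. Any other $\theta$ gives the result.
\end{proof}

The hypothesis on the quadratic coefficients will come from the following lemma.

\begin{lemma}\label{lm-pairs}
Let $q_1,\dots,q_t$ be symmetric bilinear forms on a finite $\Ff_2$-vector space, all of whose non-trivial linear combinations have rank $\geq2tN+t$. Then there are vectors $f_1,\dots,f_N$ such that, for $i\neq j$, we have $q_\iota(f_i,f_j)=1$ exactly when $\{i,j\}$ is a pair of colour $\iota$.
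\end{lemma}

\begin{proof}
We choose one pair at a time. The vectors orthogonal for all the forms to those already chosen make up a subspace of codimension $\leq tN$. On this subspace each non-trivial combination has rank $\geq t$, so the $2^t-1$ radicals do not cover it. For $f$ outside all of them, the linear forms $q_\iota(f,\cdot)$ are independent on the subspace. We can then choose the partner of $f$ with the required values.
\end{proof}

\section{Estimates for ranks of bilinear forms}\label{sec-rank}

From now on $\Sigma$ consists of $s$ \emph{small} primes, with pairwise coprime odd degrees $e_1,\dots,e_s\geq3$, and $r$ \emph{large} primes of a common degree $d$, which is a power of $2$. Let $\cZ$ be the set of $\zeta\neq1$ in $k$ such that $\zeta^{e_i}=1$ for some $i$. This $i$ is unique, and we say that $\zeta$ belongs to $\pp_i$. Let $t$ be the number of orbits $\iota$ of $\cZ$ under squaring. We assume that $r$ is large in terms of $s$, and that
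\begin{equation}\label{eq-sizes}
e_i\leq d/100,\qquad m:=\sum e_i\leq3d,\qquad t\leq r\leq\sqrt d.
\end{equation}

Each $F\in\cF^+$ has a unique unit root $\alpha_\zeta(F)\in\Oo$ reducing to $\zeta\in\cZ$. For an odd integer $K\geq1$, put
$$
\varphi(X)=(X^2-X)^K,\qquad\Lambda_\iota(F)=\sum_{\zeta\in\iota}\varphi\bigl(\alpha_\zeta(F)+2/\alpha_\zeta(F)\bigr)\in\Zz_2 .
$$
Note that $\varphi'(\zeta)\neq0$ in $k$. Let $\cV_0$ be the space of $f\in\cF$ which vanish to order $\geq2$ at every point of the small primes. This imposes at most $2m$ conditions on the large residues.

Fix $F\in x^3+\cF$, take $f_1,\dots,f_N\in\cV_0$, and apply Lemma~\ref{lm-phi} to $F,f_1,\dots,f_N$, with variables $\xi_0,\dots,\xi_N$. By Hensel's lemma, $\alpha_\zeta\in\cA_{N+1}$. When $\eps_0=0$, the function $F_\eps$ vanishes on the small primes, so its $L$-function has the factors $1-T^{e_i}$. Hence $\alpha_\zeta=[\zeta]+\xi_0\alpha'_\zeta$ with $\alpha'_\zeta\in\cA_N$. Taylor's formula gives
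\begin{equation}\label{eq-Lambda}
\Lambda_\iota\Bigl(F+\sum\eps_if_i\Bigr)\equiv\text{constant}+2\sum_{\zeta\in\iota}\varphi'([\zeta])\,\alpha'_\zeta\pmod{4\cA_N}.
\end{equation}
In particular, the $j$-fold differences of $\Lambda_\iota$ along $\cV_0$ are divisible by $2^{j+1}$. Consequently
\begin{align*}
l_\iota(f)&=\tfrac14\bigl(\Lambda_\iota(F+f)-\Lambda_\iota(F)\bigr)\bmod2,\\
q_\iota(f,f')&=\tfrac18\bigl(\Lambda_\iota(F+f+f')-\Lambda_\iota(F+f)-\Lambda_\iota(F+f')+\Lambda_\iota(F)\bigr)\bmod2
\end{align*}
are a linear form and a symmetric bilinear form on $\cV_0$, and they depend only on the coset $F+\cV_0$.

To compute $q_\iota$, let $\mathsf X\subset k$ be the set of elements of degree $d$. Write $\sigma H(x)=H(x^2)$, both for $H\in k(x)$ and for functions on a union of orbits in $\mathsf X$. On the latter, $\zeta-\sigma$ is invertible, because $\sigma^d=1$ and $\zeta^d\neq1$. If $\zeta$ belongs to $\pp_i$, put $\gamma_j=c_i^{2^j}$ and
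$$
V_\zeta=\sum_{j\bmod e_i}\frac{\zeta^{-j}}{x-\gamma_j},\qquad W_\zeta=\zeta\sum_{j\bmod e_i}\frac{\zeta^ja_{\gamma_j}}{x-\gamma_j},
$$
where the $a_{\gamma_j}$ are the residues of $F$.

\begin{lemma}\label{lm-formula}
Let $\mathsf A$ be a union of large primes, and let $f\in\cV_0$ have its poles in $\mathsf A$. For each $\zeta$ there are $U_1,U_2,U_3\in k(x)$ with the following property. Define functions on $\mathsf X\setminus\mathsf A$ by
\begin{equation}\label{eq-mahler}
\sigma Z_\zeta=\zeta(Z_\zeta+W_\zeta),\qquad\sigma Y_\zeta=\zeta(Y_\zeta+fZ_\zeta+U_1),\qquad\Xi_\zeta=V_\zeta Y_\zeta+U_2Z_\zeta+U_3 .
\end{equation}
Then for every $f'=\sum a'_c/(x-c)\in\cV_0$ without poles in $\mathsf A$,
$$
q_\iota(f,f')=\sum_ca'_c\sum_{\zeta\in\iota}\varphi'(\zeta)\,\Xi_\zeta(c).
$$
The $U_j$ are regular outside $\mathsf A$ and the small primes, and have poles of bounded order. They do not depend on the large primes outside $\mathsf A$. The function $\Xi_\zeta$ is bilinear in $f$ and $a_i$, involves no other residue of $F$, and satisfies $\Xi_{\zeta^2}(c^2)=\Xi_\zeta(c)^2$.
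\end{lemma}

\begin{proof}
Take $f_1=f$ and $f_2=f'$, and drop the index $\zeta$. By~(\ref{eq-Lambda}), we must compute the coefficient $Q$ of $\xi_1\xi_2$ in $\alpha'\bmod2$.

First set $\xi_0=0$. Then $\Psi$ has the eigenvector $\omega=V\,dx+\xi_1\omega^1+\xi_2\omega^2+\xi_1\xi_2\omega^{12}$ with eigenvalue $\zeta$, where
\begin{gather*}
(\zeta-\cC)\omega^1=\cC(fV\,dx),\qquad(\zeta-\cC)\omega^2=\cC(f'V\,dx),\\
(\zeta-\cC)\omega^{12}=\cC(f\omega^2+f'\omega^1+ff'V\,dx).
\end{gather*}
These equations are solved in turn in the span of the $\omega_c$ with $c$ in a large prime. Indeed $f$ and $f'$ vanish on the small primes and have no common pole, and $\zeta-\cC$ is invertible on the span attached to each large prime.

Lift $\omega$ to an eigenvector $\omega+\xi_0\omega^*\in\Omega^u$ with eigenvalue $\zeta+\xi_0\alpha'$. The largest order $n$ of a pole of an element of $\Omega^u$ on the small primes satisfies $n\leq\lceil(n+1)/2\rceil$, so $n\leq2$. On forms with at most double poles there, the functional $\rho=\sum\zeta^j\res_{\gamma_j}$ satisfies $\rho\circ\cC\circ(1+\xi_1f)(1+\xi_2f')=\zeta\rho$. Moreover $\rho(\omega)=e_i=1$ in $k$. Applying $\rho$ to the eigenvector equation gives $\alpha'=\zeta\rho(F\omega)$. Hence
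$$
Q=\zeta\rho(F\omega^{12})=\sum_cW(c)\res_c\omega^{12}.
$$

For a function $H$, put $H^\sharp=(\zeta-\sigma)^{-1}\sigma H$. If $\chi$ and $\chi'$ are in the above span and $(\zeta-\cC)\chi'=\cC\chi$, then $\sum H(c)\res_c\chi'=\sum H^\sharp(c)\res_c\chi$. Also $\sigma(H+H^\sharp)=\zeta H^\sharp$. Thus $Z=W+W^\sharp$, and
$$
Q=\sum_cW^\sharp(c)\res_c(f\omega^2+f'\omega^1+ff'V\,dx).
$$
The terms with $c\in\mathsf A$ are linear in the values of $\omega^2/dx$ and $f'$ on $\mathsf A$. By partial fractions, their sum is $\sum_{c\notin\mathsf A}(U(c)\res_c\omega^2+U'(c)a'_c)$, where $U$ and $U'$ have simple poles in $\mathsf A$ and do not depend on $f'$. Put $U_1=fW+U$ and $H=fZ+U_1$, so that $Y=H+H^\sharp$. Then
\begin{align*}
Q&=\sum_{c\notin\mathsf A}H(c)\res_c\omega^2+\sum_{c\notin\mathsf A}a'_c\bigl((Z+W)(\omega^1/dx+fV)+U'\bigr)(c)\\
&=\sum_{c\notin\mathsf A}a'_c\bigl(V(Y+H)+(Z+W)(\omega^1/dx+fV)+U'\bigr)(c).
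\end{align*}
The last bracket is $\Xi$. It has the required form, and it is linear in each of $f$, $V$ and $W$. The Frobenius of $k$ takes $V_\zeta$ to $\zeta^2V_{\zeta^2}$ and $W_\zeta$ to $\zeta^{-2}W_{\zeta^2}$, which gives the final assertion.
\end{proof}

\begin{lemma}\label{lm-zero}
In Lemma~\ref{lm-formula}, assume that $f\neq0$ and that the small residues of $F$ are non-zero. Let $\cZ'\subset\cZ$ satisfy $1\leq|\cZ'|\leq d/100$, and put $\Xi=\sum_{\zeta\in\cZ'}\varphi'(\zeta)\Xi_\zeta$. Then $\Xi$ vanishes on the whole orbit of $c$ for at most $2^{d/10}$ elements $c\in\mathsf X\setminus\mathsf A$.
\end{lemma}

\begin{proof}
We use two remarks about $R\in k(x)$ and $\kappa\in k^\times$. First, $\sigma R=\kappa R$ with $\kappa\neq1$ forces $R=0$, by comparing degrees. Second, if $\sigma R+\kappa R$ has a pole in $k^\times$, then it has a multiple one. Indeed, a pole of $R$ in $k^\times$ of maximal order $n$ produces one of order $2n$.

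Let $\mathcal M$ be the $k(x)$-vector space whose basis consists of the symbols $1$, then the $Z_\zeta$, then the $Y_\zeta$, for $\zeta\in\cZ'$. Let $\sigma$ act on it semilinearly, by~(\ref{eq-mahler}) and $\sigma1=1$. The element $\Xi\in\mathcal M$ is non-zero. The span $\mathcal M'$ of the $\sigma^j\Xi$ with $j<n=2|\cZ'|+1$ is stable under $\sigma$.

We claim that $1\in\mathcal M'$. Take a non-zero $\chi\in\mathcal M'$ whose last non-zero coordinate comes as early as possible, and scale that coordinate to $1$. Suppose that it is the coordinate of $Z_\zeta$ or $Y_\zeta$. By minimality, $\sigma\chi=\zeta\chi$. For $\zeta'\neq\zeta$, the first remark shows that $\chi$ involves no $Y_{\zeta'}$, and then no $Z_{\zeta'}$. If $\chi=Z_\zeta+R$, we get $\sigma R+\zeta R=\zeta W_\zeta$. If $\chi=Y_\zeta+RZ_\zeta+R'$, we get $\sigma R+R=f$. Both contradict the second remark, and the claim follows.

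Multiplied by a common denominator with no zero on $\mathsf X\setminus\mathsf A$, the coordinates of the $\sigma^j\Xi$ for $j<n$ become polynomials of degree $O(2^nrd)$. Cramer's rule gives a relation $\sum R_j\sigma^j\Xi=R\cdot1$ with polynomial coefficients, where $R\neq0$ has degree $O(n2^nrd)$. This is at most $2^{d/10}$, and every $c$ as in the statement is a root of $R$.
\end{proof}

We now fix the small primes. We choose the small residues of $F$ uniformly among non-zero values, and the points $c_j$ of the large primes uniformly in $\Ff_{2^d}$, all independently. With probability $1-o(1)$ as $r\to\infty$, the $c_j$ do define $r$ distinct primes of degree $d$.

\begin{proposition}\label{pr-rank}
With probability at least $1-2^{1-t}-o(1)$, every non-trivial linear combination of the $q_\iota$ has rank $\geq rd/10$ on $\cV_0$, whatever the large residues of $F$ are.
\end{proposition}

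\begin{proof}
Let $\mathsf A$ be the union of the first $\lfloor r/4\rfloor$ large primes and $\mathsf B$ the union of the others. We bound the rank of the pairing between the elements of $\cV_0$ with poles in $\mathsf A$ and those with poles in $\mathsf B$. A combination of the $q_\iota$ corresponds to a union of orbits $\cZ'$. Call it \emph{short} if $|\cZ'|\leq d/100$.

Condition on $\mathsf A$. There are at most $2^{rd/4+3d+t}$ choices for $f\neq0$, the small residues and a short $\cZ'$. For each of them, $\Xi$ vanishes on $\mathsf B$ with probability at most $2^{-(9d/10)(3r/4)}$, by Lemma~\ref{lm-zero}. So with probability $1-o(1)$ this never happens. Since $\Xi(c^2)=\Xi(c)^2$, the map $f\mapsto\Xi|_{\mathsf B}$ is then an injection into the $\Ff_2$-dual of the space of all $f'\in\cF$ with poles in $\mathsf B$. The vanishing conditions cost at most $2m$ on each side. Hence every short combination has rank at least $\lfloor r/4\rfloor d-4m\geq rd/5$, for all non-zero small residues.

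A combination which involves only primes with $e_i<2t$ is short, because $2ts\leq d/100$. Any other combination involves some $\pp_i$ with $e_i\geq2t$. Write it as $q'(a_i)+q''$, where $q'(a_i)$ is the part belonging to $\pp_i$. This part is short and linear in $a_i$, while $q''$ does not depend on $a_i$. If two values $a_i\neq\tilde a_i$ both gave rank $<rd/10$, then $q'(a_i-\tilde a_i)$ would have rank $<rd/5$. So, given the other residues, at most one value of $a_i$ is bad. The total probability of failure at this step is at most $2^t/(2^{2t}-1)\leq2^{1-t}$.
\end{proof}

\section{Zeta functions of hyperelliptic curves over $\Ff_2$}\label{sec-zeta}

Let $C/\Ff_q$ be a smooth projective geometrically connected curve of genus $g$, and let $P_C$ be the numerator of its zeta function. The reciprocal roots of $P_C$ come in $g$ pairs $\{\alpha_i,q/\alpha_i\}$. When they are distinct, the Galois group of $P_C$ is a subgroup of the group $W_{2g}=\{\pm1\}^g\rtimes\mathfrak S_g$ of permutations which respect the pairs.

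\begin{theorem}\label{th-main}
Let $0<\eta\leq1/10$. For every $g$ large enough in terms of $\eta$, there are at least $2^{2g-g^{1-\eta/2}}$ pairwise non-isomorphic hyperelliptic curves $C/\Ff_2$ of genus $g$ with the following properties.

\emph{(1)} The polynomial $P_C$ is irreducible over $\Qq$, and its Galois group contains $\{\pm1\}^g$.

\emph{(2)} If the odd part of $g$ exceeds $g^\eta$, then the Galois group of $P_C$ is $W_{2g}$.
\end{theorem}

There are only $O(2^{2g})$ hyperelliptic curves of genus $g$ over $\Ff_2$, so the exponential rate is optimal. The condition in (2) fails for $O(X^\eta\log X)$ integers $g\leq X$. Part (1) has no exceptions, and it suffices for the question of Howe and Zhu.

\begin{corollary}\label{cor-simple}
There is an absolute constant $g_0$ such that, for every $g\geq g_0$ and every power $q$ of $2$, there is a hyperelliptic curve of genus $g$ over $\Ff_q$ whose Jacobian is absolutely simple and for which $q,\alpha_1,\dots,\alpha_g$ are multiplicatively independent.
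\end{corollary}

\begin{proof}
The deduction is standard (compare~\cite{K2,DKZ}). Take $C$ as in the theorem, and suppose that $2^{n_0}\prod\alpha_i^{n_i}=1$. Applying the $i$-th sign change gives $(\alpha_i^2/2)^{n_i}=1$. The curves constructed below have unit roots, so $\alpha_i$ is conjugate to a $2$-adic unit. Hence $n_i=0$, and then $n_0=0$. It follows that, for each $n\geq 1$, the $n$-th powers of the $2g$ eigenvalues are distinct. They are conjugate over $\Qq$, so the numerator over $\Ff_{2^n}$ is irreducible and the Jacobian is simple over $\Ff_{2^n}$. Now take $C\otimes\Ff_q$.
\end{proof}

\begin{remark}
The same argument shows that the Galois group is unchanged by extension of the base field. So (2) also gives curves with Galois group $W_{2g}$ over every finite field of characteristic $2$.
\end{remark}

\section{Preliminaries for the proof of the main theorem}\label{sec-choice}

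Fix $\eta$ and let $g$ be large. Let $d$ be the odd power of $2$ with $g^{1-\eta}\leq d<4g^{1-\eta}$. Let $r$ be the odd integer for which $m=g-1-rd$ satisfies $d\leq m<3d$. Thus $r\asymp g^\eta$.

We use two classical facts about primes $\equiv7\pmod8$. For large $X$, there are $\gg X^{2/3}/\log X$ of them in $[X-2X^{2/3},X-X^{2/3}]$ (see~\cite{HI}). Every large integer $R\equiv5\pmod8$ has $\gg R^2/(\log R)^3$ representations as a sum of three of them (Vinogradov's theorem in progressions, see~\cite{Ay}). Note also that $2$ has odd order modulo any product of such primes.

\begin{lemma}\label{lm-degrees}
We can write $m=e_1+\dots+e_s$, with $50\leq s\ll1$ and with pairwise coprime odd integers $3\leq e_i\leq d/100$, in such a way that:

\emph{(i)} $e_1=3$, and $2$ has odd order modulo $e_i$ for $i\geq2$;

\emph{(ii)} $t\ll r^{1/25}$;

\emph{(iii)} for each $i$, the gcd of $r$ and the order of $2$ modulo $e_i$ is less than $r/3$.
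\end{lemma}

\begin{proof}
Put $\varrho=r^{1/50}$ and start with $R=m-3$. While $R\geq\varrho^2$, do the following. Let $\ell$ be the least unused prime $\equiv7\pmod8$ such that the $\ell$-part of $r$ is at most $\sqrt r$. This last condition excludes at most one prime. Put $R^*=\min(R,d/100)$, and choose $a$ with $X=R^*/\ell^a\in[\varrho,\ell\varrho)$. Pick an unused prime $u\equiv7\pmod8$ in $[X-2X^{2/3},X-X^{2/3}]$. Take $\ell^au$ as the next $e_i$ and subtract it from $R$.

We have $R^*X^{-1/3}\leq R^*-\ell^au\leq2R^*X^{-1/3}$. So each step either lowers $R$ by at least $d/200$ or divides it by at least $\varrho^{1/4}$. The number of steps and the primes $\ell$ are therefore bounded, and at the end $\varrho\leq R<\varrho^2$. Next subtract between $50$ and $57$ of the least unused primes $\equiv7\pmod8$, so that the remainder is $\equiv5\pmod8$. Write this remainder as a sum of three distinct unused primes $\equiv7\pmod8$. Only $O(R)$ representations are lost by these restrictions.

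Now (i) is clear. The order of $2$ modulo $\ell^j$ is $\gg\ell^j$, so a term $\ell^au$ contributes $O(au)=O(\varrho\log g)$ orbits. The other terms contribute $O(\varrho^2)$, which gives (ii). Finally, the order of $2$ modulo $\ell^au$ divides $\ell^a(\ell-1)(u-1)$, so its gcd with $r$ is $O(\varrho\sqrt r)$. The other $e_i$ are less than $\varrho^2$, and (iii) follows.
\end{proof}

Fix small primes of these degrees. Then~(\ref{eq-sizes}) holds and $|\Sigma|=g-1$. Write $M^{ss},M^{sl},M^{ls},M^{ll}$ for the blocks of $M$ given by the small and large primes, and $M'$ for the matrix $(M'_{ij})$ on the large primes.

\begin{definition}
A function $F\in x^3+\cF$ is \emph{admissible} if its small residues are non-zero and the following conditions hold.

(a) The characteristic polynomial of $M^{ll}$ is irreducible over $\Ff_2$.

(b) If $\lambda+\mu y$ is an eigenvalue of $M^{ll}+yM'$ over $k[y]/(y^2)$, then $\mu^d/\lambda^{d-1}$ has degree $r$ over $\Ff_2$.

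(c) The characteristic polynomial of $M^{ss}-M^{sl}(M^{ll})^{-1}M^{ls}$ is a product of one or two distinct irreducible polynomials, each of odd degree $\geq21$.

(d) We have $\sum a_c=1$.
\end{definition}

By (a), each row of $M^{ll}$ has a non-zero entry off the diagonal. So all residues of an admissible $F$ are non-zero, and $C_F$ has genus $g$.

\begin{lemma}\label{lm-admissible}
For the random choices of Proposition~\ref{pr-rank}, there is with probability $1-o(1)$ an admissible $F$ with the chosen small residues.
\end{lemma}

\begin{proof}
Let $\pp_i$ be large. Consider the linear forms in $a_i$ given by $\Tr a_i$, by $M_{ij}$ for $j\neq i$, and by $M'_{ij}$ for large $\pp_j\neq\pp_i$. By~(\ref{eq-M}), a linear relation among them makes $c_i$ a zero of a non-zero rational function of degree $\leq g$ which depends only on the other primes. So, outside an event of probability $\leq r4^{r+s}g2^{-d}$, these forms are independent for every $i$.

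Let $\mathbf 1$ denote a row of ones, and let $\kappa\in\Ff_2^r$ be the row $(\Tr c_j^3)$. The $i$-th row of $M^{sl}$ is $(\Tr f_i(c_j))_j$, where $f_i\neq0$ is the polar part of $F$ along $\pp_i$. By Weil's bound, the trace of any non-trivial combination of $x^3$ and the $f_i$, evaluated at a random $c_j$, takes each value with probability at most $2/3$. So, outside an event of probability $O((2/3)^r)$, the rows of $M^{sl}$, $\kappa$ and $\mathbf 1$ are linearly independent.

Assume both properties. By choosing the large residues we can satisfy (d) and prescribe all off-diagonal entries in the large rows of $M$. By~(\ref{eq-col}), $M^{ll}$ can be any matrix with $\mathbf 1M^{ll}=\kappa'$, where $\kappa'=\kappa+\mathbf 1M^{sl}$. The rows $\mathbf 1$ and $\kappa'$ are independent, and $GL_r(\Ff_2)$ is transitive on independent pairs. So any matrix with irreducible characteristic polynomial has a conjugate of this kind, which gives (a).

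The rows of $M^{sl}(M^{ll})^{-1}$ and $\mathbf 1=\kappa'(M^{ll})^{-1}$ are independent. We can therefore impose $\mathbf 1M^{ls}=0$, which fixes $M^{ss}$ by~(\ref{eq-col}), and still give $M^{sl}(M^{ll})^{-1}M^{ls}$ any value. This yields (c), with one factor of degree $s$ if $s$ is odd, and factors of degrees $21$ and $s-21$ otherwise.

Finally, vary one large residue $a_i$ while keeping $M$, $\Tr a_i$ and $M'_{ii}$ fixed. Only the $i$-th row of $M'$ changes, and it takes at least $2^{r-2}$ values. We have $\mu=\mathbf wM'\mathbf v/\mathbf w\mathbf v$, where $\mathbf w$ and $\mathbf v$ are left and right eigenvectors of $M^{ll}$ for $\lambda$. By (a), the entries of each of these vectors are linearly independent over $\Ff_2$. Hence $\mu$ takes at least $2^{r-2}$ values in $\Ff_{2^r}$, and at most $2^{r/2+1}$ of them violate (b).
\end{proof}

\begin{lemma}\label{lm-roots}
Let $F$ be admissible. Its unit roots are distinct, and they are of three kinds:

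\emph{(i)} the $\alpha_\zeta$, for $\zeta\in\cZ$;

\emph{(ii)} $s$ roots $1+2\theta$, where the $\theta\in\Oo$ reduce to the roots of the polynomial in \emph{(c)};

\emph{(iii)} $rd$ roots $1+y$, all conjugate over $\Qq_2$. For each eigenvalue $\lambda+\mu y$ as in \emph{(b)}, $d$ of these $y$ are the roots of an Eisenstein polynomial $R_\lambda$ over the unramified extension of degree $r$, with
$$
R_\lambda(y)\equiv y^d+2(\lambda+\mu y)\pmod{(4,2y^2)}.
$$

Moreover, if $f_1,\dots,f_N\in\cF$ satisfy $M(f_i)=0$, then each $\theta$ in \emph{(ii)}, taken for $F+\sum\eps_if_i$, is an element of $\cB_N$ as a function of $\eps$.
\end{lemma}

\begin{proof}
Besides the $\alpha_\zeta$, there are $s+rd$ unit roots $1+y$ with $v(y)>0$. They are the zeros of $\det A(y)$. Apply Lemma~\ref{lm-A} to $F,f_1,\dots,f_N$, and set the variable of $F$ equal to $1$. By~(\ref{eq-half}), the entries of $A(2\theta)/2$ are power series in $\theta$ over $\cB_N$, with coefficients tending to $0$. Modulo the maximal ideal, this matrix is $M$ plus $\theta$ times the identity on the small block. Its determinant is the separable polynomial in (c). Hensel's lemma and Weierstrass preparation give (ii) and the last assertion, and show that no other root has $v(y)\geq1$.

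Now let $0<v(y)<1$. The small block of $A(y)$ is $y$ times an invertible matrix. Half of its Schur complement is
$$
\frac{y^d}2+M^{ll}+yM'+O(y^2)+O(2/y).
$$
Since $M^{ll}$ is invertible, this matrix can be singular only if $v(y)=1/d$. In that case, since the eigenvalues of $M^{ll}$ are simple, we must have $y^d/2\equiv\lambda+\mu y\pmod{y^2}$ for one of them. The $r$ values of $\lambda$ are conjugate, so each accounts for $d$ roots. These are the roots of a monic polynomial $R_\lambda$ over the unramified extension of degree $r$. It is Eisenstein because $v(y)=1/d$, and the congruence for $y^d/2$ identifies its two lowest coefficients.
\end{proof}

Let $\Gamma_\lambda$ be the set of $d$ roots of $h_F$ which come from $R_\lambda$, and let $\Gamma$ be the union of these sets. Let $\Delta$ be the set of the other roots of $h_F$. Thus $|\Delta|=m+1\leq3d$, the elements of $\Delta$ are unramified over $\Qq_2$, and $\beta_0\equiv4\pmod8$ by Lemma~\ref{lm-beta}.

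\section{Proof of irreducibility}

Let $K$ be the least odd integer with $2^K\geq2^{11}t^2$. Put $B=3d\cdot11^K$, and let $J$ be the least integer with $2^J\geq4tB$. Then $11^K\ll t^7$, so the integer $N$ of Section~\ref{sec-cube} satisfies
\begin{equation}\label{eq-N}
tN\ll t^{10}d\ll r^{2/5}d.
\end{equation}
By Proposition~\ref{pr-rank} and Lemma~\ref{lm-admissible}, for at least half of the choices of the $c_j$ there is an admissible $F$ for which the rank bound of Proposition~\ref{pr-rank} holds. Fix such a choice.

Let $\cV\subset\cV_0$ be the subspace on which $M$, $M'$, $\sum a_c$ and all the $l_\iota$ vanish. It has codimension $O(r^2)$, and every element of $F+\cV$ is admissible. By~(\ref{eq-N}), Lemma~\ref{lm-pairs} applies to the $q_\iota$ on $\cV$ and gives vectors $f_1,\dots,f_N$.

Take any $F^*\in F+\cV$, and consider $F^*+\sum\eps_if_i$. By~(\ref{eq-Lambda}), the functions $\Lambda_\iota$ satisfy the hypotheses of Proposition~\ref{pr-cube}. Put $z_1=\varphi(\beta_0)$. Let $z_2$ and $z_3$ be the sums of $\varphi(\alpha+2/\alpha)$ over the roots $\alpha$ of kind (ii) attached to the factors in (c), with $z_3=0$ if there is only one factor. These functions take values in $\Zz_2$. The function $\beta_0$ lies in $\cA_N$, being given by the formula~(\ref{eq-b}), and it is $\equiv4\pmod8$ everywhere. So $\beta_0\in2\cB_N$ by~(\ref{eq-half}). For $\alpha$ of kind (ii), we have $\alpha+2/\alpha-1\in2\cB_N$ by Lemma~\ref{lm-roots}. Hence $z_j\in2^K\cB_N$ for each $j$.

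Let $\eps$ be given by Proposition~\ref{pr-cube}, and let $h$ be the polynomial attached to $F^*+\sum\eps_if_i$. We claim that $h$ is irreducible. If not, then since $\Gamma$ is a single orbit over $\Qq_2$, there is a monic factor $h_1\in\Zz[X]$ of degree $n\geq1$ whose roots form a union of $2$-adic orbits in $\Delta$. There are three cases.

Suppose that $h_1$ has a root of kind (i). Then the sum of $\varphi(\beta)$ over the roots of $h_1$ is one of the sums in Proposition~\ref{pr-cube}. But it is a rational integer of absolute value at most $B$, because $|X^2-X|\leq11$ on $[-2\sqrt2,2\sqrt2]$. This is a contradiction.

Suppose that $h_1$ has no root of kind (i), but has one of kind (ii). Then $n\geq21$, and all its roots except possibly $\beta_0$ are $\equiv1\pmod2$. So its discriminant is a non-zero multiple of $2^{(n-1)(n-2)}$. On the other hand, the monic Chebyshev polynomial of degree $j$ for $[-2\sqrt2,2\sqrt2]$ is bounded there by $2\cdot2^{j/2}$. Writing the Vandermonde determinant in terms of these polynomials, Hadamard's inequality bounds the discriminant by $(4n)^n2^{n(n-1)/2}$. Hence $(n-1)(n-4)/2\leq n\log_2(4n)$, which is false for $n\geq21$.

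The remaining case is $h_1=X-\beta_0$. It is impossible, since no integer of absolute value $\leq2\sqrt2$ is $\equiv4\pmod8$. The claim is proved.

\medskip
We now count the curves. Every coset of the span of the $f_i$ in $F+\cV$ contains a function with $h$ irreducible. This gives at least $2^{rd-2m-O(r^2)-N}$ functions for each of at least $2^{rd-1}/(d^rr!)$ sets $\Sigma$. By~(\ref{eq-N}), the total is at least $2^{2g-O(g^{1-3\eta/5})}$. Distinct functions define distinct quadratic extensions of $\Ff_2(x)$, because their difference has a simple pole. A hyperelliptic curve arises from at most $|PGL_2(\Ff_2)|=6$ such extensions. This gives the number of curves stated in Theorem~\ref{th-main}.

\section{Proof of the statements on the Galois group}

Let $F$ be admissible with $h_F$ irreducible. It remains to check (1) and (2) of Theorem~\ref{th-main} for $C=C_F$. Let $D=\Gal(\overline{\Qq}_2/\Qq_2)$, and let $I\subset D$ be the inertia group. It fixes $\Delta$ pointwise and preserves each $\Gamma_\lambda$.

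\begin{lemma}\label{lm-inertia}
\emph{(1)} The group $I$ is $2$-transitive on each $\Gamma_\lambda$.

\emph{(2)} For $\lambda\neq\lambda'$, the stabilizer in $I$ of a point of $\Gamma_\lambda$ fixes no point of $\Gamma_{\lambda'}$.

\emph{(3)} Let $\mathbf L$ be the field generated over $\Qq_2$ by all unit roots except the two $\alpha_\zeta$ with $\zeta^3=1$. Then $\mathbf L$ contains no quadratic extension of $\Qq_2$.
\end{lemma}

\begin{proof}
By (b), each $\mu$ is non-zero. Let $T_0/\Qq_2$ be the smallest unramified extension which contains the generators of $\mathbf L$ of kinds (i) and (ii) and the coefficients of the $R_\lambda$, and whose residue field splits all the polynomials $X^d+\mu X$. Its degree is odd, by Lemma~\ref{lm-degrees}~(i), by (c), and because $r$, $\log_2d$ and $d-1$ are odd. Put $T=T_0(\varpi)$ with $\varpi^{d-1}=2$. This field is Galois of odd degree over $\Qq_2$.

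For a root $y$ of $R_\lambda$, the polynomial $R_\lambda(y+\varpi X)/(2\varpi)$ is integral and reduces to $X^d+\mu X$. By Hensel's lemma, $R_\lambda$ splits in $T(y)$, which is totally ramified of degree $d$ over $T$. Sending $\tau$ to the residue of $(\tau y-y)/\varpi$ identifies $G_\lambda=\Gal(T(y)/T)$ with the additive group of roots of $X^d+\mu X$. If $\gamma\in I$ multiplies $\varpi$ by the root of unity $\rho$, then conjugation by $\gamma$ acts on $G_\lambda$ as multiplication by the residue of $\rho$. All $(d-1)$-th roots of unity occur, so $I$ is transitive on the non-trivial elements of $G_\lambda$. Since $G_\lambda$ acts regularly on $\Gamma_\lambda$, this proves (1).

Let $\mathbf L'\supset\mathbf L$ be the compositum of the fields $T(y)$. The group $\Gal(\mathbf L'/T)$ embeds in $\prod G_\lambda$. If $\rho\neq1$, then $\tau\mapsto\gamma\tau\gamma^{-1}\tau^{-1}$ is an injective, hence bijective, endomorphism of this group. So every quadratic character of $\Gal(\mathbf L'/\Qq_2)$ factors through $\Gal(T/\Qq_2)$ and is trivial. This proves (3).

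If (2) fails, then a root $y'$ of $R_{\lambda'}$ lies in $\Qq_2^{\rm ur}(y)$. Both are uniformizers, so $y'=b_1y+b_2y^2+\cdots$ with $b_j\in\Oo$ and $b_1$ a unit. Let $b$ be the residue of $b_1$. Then $\lambda'=b^d\lambda$. For $\tau\in I$, the residue of $(\tau y'-y')/\varpi$ is $b$ times that of $(\tau y-y)/\varpi$, so $\mu'=b^{d-1}\mu$. Hence $\mu'^d/\lambda'^{d-1}=\mu^d/\lambda^{d-1}$, contrary to (b).
\end{proof}

Let $G\subset W_{2g}$ be the Galois group of $P_C$. The two roots $\alpha_\zeta$ with $\zeta^3=1$ generate the unramified quadratic extension of $\Qq_2$. The roots of $X^2-\beta_0X+2$ generate a ramified one. By Lemma~\ref{lm-inertia}~(3), the compositum of these two fields is linearly disjoint from $\mathbf L$. So $D$ provides two elements of $G$. The first exchanges the two eigenvalues above $\beta_0$ and fixes all the others. The second acts as a transposition on the roots of $h_F$. Since $G$ is transitive on the roots of $h_F$, the conjugates of the first element generate $\{\pm1\}^g$. This proves Theorem~\ref{th-main}~(1).

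Assume now that the odd part of $g$ exceeds $g^\eta$, so that $d\nmid g$. A primitive permutation group containing a transposition is the full symmetric group. It therefore suffices to show that $G$ is primitive on the roots of $h_F$. Suppose that there is a system of blocks of size $b$, with $1<b<g$.

Let a block contain $\beta\in\Gamma_\lambda$ and another point $\beta'$. If $\beta'\notin\Gamma_\lambda$, then the stabilizer of $\beta'$ in $I$ preserves the block and moves $\beta$. This is clear if $\beta'\in\Delta$, and follows from Lemma~\ref{lm-inertia}~(2) otherwise. In all cases the block contains two points of $\Gamma_\lambda$, and hence all of $\Gamma_\lambda$ by Lemma~\ref{lm-inertia}~(1). The blocks which meet $\Gamma$ are permuted transitively by $D$. If there are $c$ of them, then $c\mid r$, and each contains exactly $rd/c$ points of $\Gamma$.

The block of $\beta_0$ is stable under $D$. It cannot meet $\Gamma$, since it would then contain more than $g/2$ points. So $rd/c\leq b\leq|\Delta|\leq3d$, that is, $c\geq r/3$. Since $b\mid g$ and $d\nmid g$, we have $b\neq rd/c$, so the $c$ blocks also meet $\Delta$. Some orbit of $D$ in $\Delta$ therefore has length divisible by $c$. But each such length is at most $s$ or divides the order of $2$ modulo some $e_i$. This contradicts Lemma~\ref{lm-degrees}, and Theorem~\ref{th-main} is proved.

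\end{document}
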